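\documentclass[10pt,a4paper]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemm}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{ex}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\la}{\Lambda}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\re}{\operatorname{Re}}

\title{Schlesinger membranes and Hilbert's twenty-first problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a finite criterion for the Riemann-Hilbert problem, valid for
all representations in all dimensions. If a representation of dimension
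$n$ is the monodromy of a Fuchsian system with $m$ given poles, then it
is the monodromy of one whose exponents have real parts bounded by an
explicit function of $n$ and $m$. As a consequence, it is decidable
whether a linear differential system over $\Qb(z)$ has a Fuchsian form,
and the counterexamples to Hilbert's twenty-first problem form an
analytically constructible set. The proof places the iterates of a
Schlesinger transformation on a line in one membrane of the Bruhat-Tits
building, as Corel did for the lattices of G\'erard and Levelt. It then
shows that a well chosen line comes back to the trivial bundle in
bounded time.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $S=\{a_1,\ldots,a_m\}$ be a finite subset of the Riemann sphere,
with the coordinate chosen so that $\infty\notin S$. A {\em Fuchsian
system} of size $n$ with poles in $S$ is a system
\begin{equation}\label{fuchs}
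\frac{dX}{dz}=\sum_{i=1}^m\frac{B_i}{z-a_i}\,X\quad\textrm{with }
B_i\in \mathrm{M}_n(\C)\textrm{ and }\sum_{i=1}^m B_i=0.
\end{equation}
Hilbert's twenty-first problem, or Riemann-Hilbert problem, asks which
representations $\chi:\pi_1(\PP\setminus S)\to\GL_n(\C)$ occur as the
monodromy of such a system. We call these {\em realisable}. Equivalently,
it asks which systems $dX/dz=A(z)X$ with regular singularities can be
brought to the form (\ref{fuchs}) by a gauge transformation
\begin{equation}\label{gauge}
A_{[P]}=P^{-1}AP-P^{-1}\frac{dP}{dz}\quad\textrm{with }P\in\GL_n(\C(z)).
\end{equation}
The monodromy determines the eigenvalues of the $B_i$ only modulo $\Z$.
There are therefore infinitely many choices to examine, and the failure
of finitely many of them does not obviously prove anything.

The known results are of three kinds. Bolibruch showed that
non-realisable representations exist as soon as $n=3$, and they have been
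classified in dimensions 3 and 4 \cite{AB,Gl}. Beyond these dimensions
the problem has remained open, see the introduction of \cite{BMM}.
Secondly, there are general conditions. Irreducibility is sufficient, by
Bolibruch and Kostov \cite{AB,Ko}, and so is the existence of a stable
bundle with logarithmic connection having monodromy $\chi$ \cite{Bo}.
The existence of a semistable one is necessary, but it is not sufficient,
even for $n=3$. Vyugin \cite{Vy} showed that these two stability
conditions can be tested algorithmically. His work is the closest to
ours, and it leaves aside the representations which satisfy the second
condition and not the first. Thirdly, there are methods for finding
Fuchsian forms. Compoint and Corel \cite{CC} search for them in the
Bruhat-Tits building. The algorithms used for Feynman integrals
\cite{Le,LP} move the exponents by elementary transformations, and treat
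Fuchsian forms whose exponents are normalised in advance. We know of no
earlier bound or decision procedure that applies to every representation.

Our starting point is an idea of Corel \cite{Co}. He observed that the
saturated lattices of G\'erard and Levelt \cite{GL} all belong to one
{\em membrane}, spanned by the iterated derivatives of a basis, where
they are represented by points depending linearly on the parameter. They
can then be compared through the minors of a single matrix, and no gauge
transformation has to be computed. We show that the iterates of a
Schlesinger transformation \cite{JM} have the same property
(proposition~\ref{memb}). Along the resulting line, the degrees of all
quotient connections are affine functions, and triviality of the bundle
is expressed by minors of controlled degree (corollaries~\ref{deg}
and~\ref{minors}).

Starting from a Fuchsian system with large exponents, we choose a line
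along which the exponents decrease and semistability is preserved
(proposition~\ref{dir}). The bundle need not stay trivial, but it must
become trivial again in bounded time (proposition~\ref{ret}). This gives
our main result (theorem~\ref{main}): {\em for $n,m\geq2$, every
realisable representation is the monodromy of a system (\ref{fuchs}) in
which the real parts of the eigenvalues of all the $B_i$ are at most
\begin{equation}\label{const}
C=2^{2^{6(nm)^4}}
\end{equation}
in absolute value.} The bound depends neither on $\chi$ nor on the
position of the poles. It yields a necessary and sufficient condition
involving a bounded set of lattices, and shows that the non-realisable
representations form a constructible set (corollary~\ref{crit}). It also
yields an algorithm which decides whether a system over $\Qb(z)$ has a
Fuchsian form, and finds one if it does (theorem~\ref{algo}).

Two further ideas are borrowed. The choice of the line uses simultaneous
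approximation in the manner of Frank and Tardos \cite{FT}. The bound on
the return time counts irreducible components as in the zero estimates of
Masser and W\"ustholz \cite{MW}, see also \cite{NY}. We do not expect
(\ref{const}) to be close to optimal. The input of the algorithm is a
differential system: when $\chi$ is given by monodromy matrices, the
criterion is still finite but is transcendental in their entries, and we
make no claim of decidability.

\section{Logarithmic connections}

Throughout, $n,m\geq2$ and $N=nm$. Let $\OO=\C[[t]]$ and $K=\C((t))$,
with valuation $v$. Let $V$ be a finite dimensional $K$-vector space with
a $\C$-linear operator $\theta$ such that
$$\theta(fx)=t\frac{df}{dt}\,x+f\,\theta x\quad\textrm{for }f\in K
\textrm{ and }x\in V.$$
A {\em lattice} is the $\OO$-span of a basis of $V$. The {\em index}
$[\la:\la']$ of two lattices is the valuation of the determinant of a
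basis of $\la'$ in a basis of $\la$. A lattice $\la$ is {\em logarithmic}
if $\theta\la\subset\la$. Its {\em exponents} $\beta_j$ are then the
eigenvalues of $\theta$ on $\la/t\la$, with multiplicities. The
eigenvalues of $\theta$ on $t^r\la/t^{r+1}\la$ are the $\beta_j+r$.

\begin{lemm}\label{dist}
Let $\la$ and $\la'$ be logarithmic lattices, the real parts of whose
exponents are bounded in absolute value by integers $\rho$ and $\rho'$.
Then $\la'\subset t^{-\rho-\rho'}\la$.
\end{lemm}

\begin{proof}
Let $r$ be the largest integer such that $\la'\subset t^r\la$. The
induced map $\la'/t\la'\to t^r\la/t^{r+1}\la$ is non-zero and commutes
with $\theta$, so these two spaces have an eigenvalue in common. Hence
$r$ is the difference of an exponent of $\la'$ and an exponent of $\la$.
\end{proof}

\subsection{Semistable pairs}

A {\em pair} $(E,\nabla)$ is a vector bundle on $\PP$ with a connection
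$\nabla:E\to E\otimes\Omega^1(S)$. At $a_i$ we put $t=z-a_i$ and
$\theta=\nabla_{t\,d/dt}$. The completed stalk $\la_i$ of $E$ is a
logarithmic lattice, with exponents $\beta_{i1},\ldots,\beta_{in}$, and
the residue theorem gives Fuchs' relation
\begin{equation}\label{rel}
\deg E=-\sum_{i,j}\beta_{ij}.
\end{equation}
Replacing the $\la_i$ by other logarithmic lattices gives a pair with the
same monodromy, and all pairs with this monodromy arise in this way
\cite{De}. The systems (\ref{fuchs}) correspond to the pairs with $E$
trivial, the exponents being the eigenvalues of the $-B_i$.

A {\em quotient} of a pair is the quotient by a subbundle invariant under
$\nabla$. A pair is {\em semistable} if it has degree $0$ and all its
quotients have non-negative degree. The next lemma is well known
\cite{AB,Bo}.

\begin{lemm}\label{ss}
A pair with $E$ trivial is semistable. If a pair of rank $n$ is semistable
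and $E\simeq\bigoplus_j\OO_{\PP}(k_j)$, then $|k_j|\leq N$ for all $j$.
\end{lemm}

\begin{proof}
The quotients of a trivial bundle have non-negative degree. For the
second statement, assume that $k_1\geq\cdots\geq k_n$ and that
$k_j-k_{j+1}>m-2$ for some $j$. Let $F$ be the sum of the first $j$
summands. Since $\Omega^1(S)$ has degree $m-2$, the linear map
$F\to (E/F)\otimes\Omega^1(S)$ induced by $\nabla$ is zero. So $F$ is
invariant and $\deg E/F<0$, which is excluded. Therefore
$k_1-k_n\leq(n-1)(m-2)$, while $k_1\geq0\geq k_n$.
\end{proof}

\section{Membranes and lattices}

Let $v_1,v_2,\ldots$ be a finite family of vectors spanning $V$. To an
integer point $u$, with one coordinate for each vector, we attach the
lattice
$$\la(u)=\sum_l\OO\,t^{-u_l}v_l.$$
These lattices form the {\em affine membrane} spanned by the family
\cite{KT,JSY,Co}. Fix a lattice $\la$ and a basis of it. For a subfamily
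$\omega$ of $\dim V$ vectors, let $p(\omega)$ be the valuation of its
determinant in this basis. The function $p$ is the {\em valuated matroid}
of the membrane. A generating family of a lattice contains a basis, and a
proper sublattice has a larger index. Hence the index is the tropical
polynomial
\begin{equation}\label{trop}
[\la:\la(u)]=\min_{\omega}\Big(p(\omega)-\sum_{l\in\omega}u_l\Big).
\end{equation}
The subfamilies attaining the minimum, called {\em $u$-minimal}, are
those for which $(t^{-u_l}v_l)_{l\in\omega}$ is a basis of $\la(u)$. One
of them can be found by the greedy algorithm \cite{DW}.

The membrane studied in \cite{Co} is spanned by the vectors $\theta^jf_l$,
where $(f_l)$ is a basis of $\la$. It contains the lattice which appears
in the following criterion \cite{GL}.

\begin{thm*}[G\'erard, Levelt]
Let $\la$ be any lattice in $V$, and $n=\dim V$. Then $V$ contains a
logarithmic lattice, that is, the singularity is regular, if and only if
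$F(\la)=\la+\theta\la+\cdots+\theta^{n-1}\la$ is logarithmic.
\end{thm*}

We shall replace the powers of $\theta$ by other polynomials in $\theta$.

\section{The Schlesinger membranes}

Fix $\beta\in\C^n$, $\mu\in\Z^n$, and an integer $h\geq1$ with
$|\mu_j|\leq h$ for all $j$. Given an integer $H\geq0$, we say that
$\beta$ is {\em $H$-separated} if
$$\beta_j-\beta_l\notin\{-H,\ldots,H\}\quad\textrm{whenever }
\mu_j\neq\mu_l.$$
For each value $c$ taken by $\mu$, put
\begin{equation}\label{pc}
P_c(X)=\prod_{j\,:\,\mu_j\neq c}\ \prod_{r=0}^{H}(X-\beta_j-r).
\end{equation}

In order to include quotients, we consider a logarithmic lattice $\la$
whose exponents form a subfamily $(\beta_j)_{j\in J}$ of $\beta$. Given a
basis $(e_j)_{j\in J}$ of $\la$, let $\la^c$ be the span of the $e_j$
with $\mu_j=c$. The basis is {\em adapted to order $H$} if, for each $c$,
we have $\theta\la^c\subset\la^c+t^{H+1}\la$ and the eigenvalues induced
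on $\la^c/t\la^c$ are the $\beta_j$ with $j\in J$ and $\mu_j=c$. We
recall the classical splitting lemma.

\begin{lemm}\label{split}
If $\beta$ is $H$-separated, then $\la$ has a basis adapted to order $H$.
\end{lemm}

\begin{proof}
Let $M$ be the matrix of $\theta$. Exponents with different values of
$\mu$ are distinct, so we may assume that $M_0=M(0)$ is block diagonal
with the required eigenvalues. Suppose that $M$ is block diagonal modulo
$t^r$, with $1\leq r\leq H$. The change of basis $I+t^rX$ adds
$t^r(M_0X-XM_0+rX)$ to $M$ modulo $t^{r+1}$. On the off-diagonal blocks,
the operator $X\mapsto M_0X-XM_0+rX$ has eigenvalues
$\beta_j-\beta_l+r\neq0$. We can thus make $M$ block diagonal modulo
$t^{r+1}$.
\end{proof}

\begin{prop}\label{memb}
Let $\beta$ be $H$-separated, let $(e_j)$ be adapted to order $H$, and
let $f_1,\ldots,f_n$ be any generators of $\la$. For every integer $s$
with $2|s|h\leq H$, we have
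\begin{equation}\label{line}
\la_s:=\bigoplus_{j\in J}\OO\,t^{s\mu_j}e_j
=\sum_{c,\,l}\OO\,t^{sc}P_c(\theta)f_l.
\end{equation}
This lattice is logarithmic with exponents $\beta_j+s\mu_j$, and its
basis $(t^{s\mu_j}e_j)$ is adapted to order $H-2|s|h$.
\end{prop}

\begin{proof}
The matrix of $\theta$ in the basis $(t^{s\mu_j}e_j)$ has entries
$t^{s(\mu_l-\mu_j)}M_{jl}+s\mu_j\delta_{jl}$. Its off-diagonal blocks are
divisible by $t^{H+1-2|s|h}$, which proves the last sentence.

The space $\la/t^{H+1}\la$ is the direct sum of the $\theta$-stable
subspaces $\la^c/t^{H+1}\la^c$. The characteristic polynomial of $\theta$
on the summand of index $c'$ divides $P_c$ if $c'\neq c$, so
$P_c(\theta)$ kills this summand. Moreover $P_c(\beta_j)\neq0$ when
$\mu_j=c$, so $P_c(\theta)$ is invertible on $\la^c/t\la^c$. The vectors
$v_{c,l}=P_c(\theta)f_l$ therefore lie in $\la^c+t^{H+1}\la$, and for
fixed $c$ their classes span $\la^c/t\la^c$.

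Since $t^{|s|h}\la\subset\la_s$ and $H+1-|s|h>|s|h$, we get
$t^{sc}v_{c,l}\in\la_s$. For each $c$, select among the $v_{c,l}$ a basis
of $\la^c/t\la^c$, and let $\omega$ be the family of all selected
vectors. It is a basis of $\la$, so $p(\omega)=0$. The vectors
$t^{sc}v_{c,l}$ coming from $\omega$ thus span a sublattice of $\la_s$
whose index in $\la$ is $s\sum_{j\in J}\mu_j=[\la:\la_s]$. They form a
basis of $\la_s$.
\end{proof}

\begin{defn}
The membrane spanned by the vectors $P_c(\theta)f_l$ is called the
\emph{Schlesinger membrane} of $\la$ in the direction $\mu$. The lattice
$\la_s$ is represented in it by the point with coordinates $u_{c,l}=-sc$.
\end{defn}

The proof shows that a single subfamily $\omega$ is minimal in
(\ref{trop}) at all these points. The right-hand side of (\ref{line})
does not involve the adapted basis, and a basis adapted to some order is
adapted to all smaller orders. So $\la_s$ depends neither on the basis
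nor on $H$. The last sentence of the proposition then gives
\begin{equation}\label{comp}
(\la_s)_{s'}=\la_{s+s'}\quad\textrm{if }2(|s|+|s'|)h\leq H.
\end{equation}

We now return to the sphere, and fix from here on
$$h=(4N)^N.$$
A {\em marked pair} $x=(E,\nabla,\beta)$ is a pair of rank $n$ and degree
$0$, together with a numbering $\beta=(\beta_{ij})\in\C^N$ of its
exponents. A {\em direction} is a vector $\mu=(\mu_{ij})\in\Z^N$ with
$\sum\mu_{ij}=0$ and $|\mu_{ij}|\leq h$. We call $\beta$ $H$-separated if
it is so at every point $a_i$. In that case, for $2|s|h\leq H$, replacing
each $\la_i$ by $(\la_i)_s$ gives a marked pair
$$x_s=(E_s,\nabla,\beta+s\mu).$$
Its degree is $0$ by (\ref{rel}). The quotients $Q$ of $E$ and $Q_s$ of
$E_s$ correspond to each other, since the two pairs agree outside $S$.

\begin{cor}\label{deg}
For every quotient $Q$ of $(E,\nabla)$, there is a set $J$ of indices
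$(i,j)$ such that
$$\deg Q_s=-\sum_{(i,j)\in J}(\beta_{ij}+s\mu_{ij})\quad\textrm{for }
2|s|h\leq H.$$
\end{cor}

\begin{proof}
The exponents of $Q$ form a subfamily $(\beta_{ij})_{(i,j)\in J}$ of
$\beta$. The lattice of $Q_s$ at $a_i$ is the image of $(\la_i)_s$. The
projection commutes with $\theta$, so this image is given by the
right-hand side of (\ref{line}), with the $f_l$ replaced by their images.
By proposition~\ref{memb} applied to the lattice of $Q$, its exponents
are the $\beta_{ij}+s\mu_{ij}$ with $(i,j)\in J$. We conclude by
(\ref{rel}).
\end{proof}

Let $\kk=(k_1\geq\cdots\geq k_n)$ satisfy $\sum k_j=0$ and $|k_j|\leq N$,
and put $E_{\kk}=\bigoplus_j\OO_{\PP}(k_j)$. The couples
$(\nabla,\beta)$, where $\nabla$ is a logarithmic connection on $E_{\kk}$
and $\beta\in\C^N$ is arbitrary, form an affine space
$\mathbb{A}_{\kk}$. Since $n\leq N/2$, we have
\begin{equation}\label{dims}
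\dim\mathbb{A}_{\kk}\leq n^2(2N+m)+N\leq N^3,\qquad
\dim\operatorname{Aut}E_{\kk}\leq n^2(2N+1)\leq N^3.
\end{equation}
The marked pairs form a closed subscheme
$X_{\kk}\subset\mathbb{A}_{\kk}$, defined by equations of degree at most
$n$.

\begin{cor}\label{minors}
Let $H\geq N$ and $2|s|h\leq H$. There is a set of polynomials on
$\mathbb{A}_{\kk}$, of degree at most $2N^2H^2$, with the following
property. At a point of $X_{\kk}$ where $\beta$ is $H$-separated, they
all vanish if and only if $E_s$ is not trivial.
\end{cor}

\begin{proof}
As $E_s$ has degree $0$, it is trivial if and only if
$H^1(E_s(-\infty))=0$. The bundle $\tilde E=E_{\kk}(HS-\infty)$ has
$H^1(\tilde E)=0$, and there is an exact sequence
$$0\to E_s(-\infty)\to\tilde E\to\bigoplus_i t^{-H}\la_i/(\la_i)_s\to0.$$
Since $t^H\la_i\subset(\la_i)_s$, the bundle $E_s$ is trivial if and only
if the space $\bigoplus_i t^{-H}\la_i/t^H\la_i$, of dimension $2HN$, is
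spanned by the image of $H^0(\tilde E)$ and the images of the
$(\la_i)_s$. Fix a basis $(f_l)$ of each $\la_i$. By (\ref{line}), the
image of $(\la_i)_s$ is spanned over $\C$ by the vectors
$t^{sc+r}P_c(\theta)f_l$ with $0\leq r<2H$.

The image of $H^0(\tilde E)$ does not depend on $(\nabla,\beta)$. The
Taylor coefficients of the matrix of $\theta$ are affine functions on
$\mathbb{A}_{\kk}$. By (\ref{pc}), the coordinates of
$t^{sc+r}P_c(\theta)f_l$ are therefore polynomials of degree at most
$n(H+1)\leq NH$. We take the minors of size $2HN$ of the matrix formed by
all these spanning vectors.
\end{proof}

\subsection{The choice of a direction}

Multiplying all the exponents by a positive number does not change the
signs of the sums in corollary~\ref{deg}. We would thus like to move
straight towards the origin. A short integral vector can play this role,
by the argument of \cite{FT}.

\begin{prop}\label{dir}
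Let $x$ be a semistable marked pair, $b=\re\beta\in\R^N$ and
$R=\|b\|_{\infty}$. Let $T\geq1$ be an integer such that $R>8h^2(T+1)$.
There is a direction $\mu$ such that, for $0\leq s\leq T$,
\begin{enumerate}[i)]
\item $\beta+s\mu$ is $2(T+1)h$-separated,
\item $x_s$ is semistable,
\item $\|b+s\mu\|_1\leq\|b\|_1-s$.
\end{enumerate}
\end{prop}

\begin{proof}
By Dirichlet's theorem, there are an integer $1\leq q\leq(4N)^N=h$ and a
vector $\mu\in\Z^N$ such that
$$\Big\|\mu+\frac{q}{R}\,b\Big\|_{\infty}\leq\frac1{4N}.$$
In particular $|\mu_{ij}|\leq q\leq h$. Let $\ell$ be a linear form on
$\R^N$ with coefficients in $\{0,1,-1\}$. Then $\ell(\mu)$ is an integer
and $|\ell(\mu)+q\ell(b)/R|\leq1/4$. So if $\ell(\mu)\neq0$, the number
$\ell(b)$ has the opposite sign and
\begin{equation}\label{big}
|\ell(b)|\geq\frac{R}{2h}\,|\ell(\mu)|.
\end{equation}
Since $T\leq R/4h$, we obtain in all cases
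\begin{equation}\label{sign}
\ell(b+s\mu)=\lambda\,\ell(b)\quad\textrm{for some }
\lambda\in[\tfrac12,1].
\end{equation}

If $\ell$ is the sum of all coordinates, then $\ell(b)=0$ by
(\ref{rel}). Hence $\ell(\mu)=0$, and $\mu$ is a direction. If $\ell$ is
the difference of two coordinates at which $\mu$ takes different values,
(\ref{big}) and (\ref{sign}) give $|\ell(b+s\mu)|\geq R/4h>2(T+1)h$. This
proves i), and in particular $x_s$ is defined. If $\ell$ is the sum over
the set $J$ of corollary~\ref{deg}, we get
$\deg Q_s=\lambda\deg Q\geq0$, which proves ii). Finally, by
(\ref{sign}), no coordinate increases in absolute value or changes sign.
A coordinate with $|b_{ij}|=R$ has $|\mu_{ij}|=q$, so its absolute value
decreases by $sq$. This proves iii).
\end{proof}

\section{Return to the trivial bundle}

Proposition~\ref{dir} says nothing about the triviality of $E_s$. What it
provides, through lemma~\ref{ss}, is that the $x_s$ stay in a family of
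finite type. In this section, the direction $\mu$ is fixed.

\subsection{The stack of marked pairs}

A family of marked pairs over a scheme consists of a family of bundles, a
relative logarithmic connection, and functions $\beta_{ij}$ such that the
residue at $a_i$ has characteristic polynomial $\prod_j(X-\beta_{ij})$.
These form an algebraic stack, affine and of finite type over the stack
of vector bundles \cite{LM}. Let $\BB$ be the open substack where the
splitting type satisfies $|k_j|\leq N$. Let $\Theta\subset\BB$ be the
closed subset where $E$ is not trivial.

We only use the topology of $\BB$ and the dimension of its irreducible
locally closed subsets. Both have a concrete description. The marked
pairs of $\BB$ equipped with a basis of $H^0(E(N))$ form a scheme of
finite type, and $\BB$ is its quotient by the connected group
$G=\GL_{n(N+1)}$. Closed subsets of $\BB$ correspond to $G$-invariant
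closed subsets of this scheme, and dimensions are lowered by $\dim G$.
The locus of splitting type $\kk$ is the quotient of $X_{\kk}$ by
$\operatorname{Aut}E_{\kk}$. By (\ref{dims}), {\em every irreducible
locally closed subset of $\BB$ has its dimension in $[-N^3,N^3]$}.

Lemma~\ref{split} and proposition~\ref{memb} hold, with the same proofs,
when $\C$ is replaced by a local $\C$-algebra in which the elements
$\beta_j-\beta_l-r$ are invertible for $\mu_j\neq\mu_l$ and $|r|\leq H$.
Formula (\ref{line}) commutes with base change. Hence $x\mapsto x_1$ and
$x\mapsto x_{-1}$ are morphisms on the open substack where $\beta$ is
$2h$-separated. Define two open substacks of $\BB$ by
\begin{align*}
U&=\{x\in\BB : \beta\textrm{ and }\beta+\mu
\textrm{ are $4h$-separated, and }x_1\in\BB\},\\
U'&=\{x\in\BB : \beta\textrm{ and }\beta-\mu
\textrm{ are $4h$-separated, and }x_{-1}\in\BB\}.
\end{align*}
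By (\ref{comp}), the map $\sigma(x)=x_1$ is an isomorphism from $U$ onto
$U'$.

For $w\geq0$, let $U_w$ be the open set of the $x\in\BB$ at which the
iterate $\sigma^w$ is defined and $\beta$ is $2(w+1)h$-separated. On
$U_w$ we have $\sigma^sx=x_s$ for $0\leq s\leq w$, again by
(\ref{comp}). Put
$$Z_w=\{x\in U_w : \sigma^sx\in\Theta\textrm{ for }0\leq s\leq w\}.$$
This set is closed in $U_w$.

\begin{lemm}\label{count}
The number of irreducible components of $Z_w$ is at most
$$\nu(w)=h\big(h^3(w+1)^2\big)^{N^3}.$$
\end{lemm}

\begin{proof}
We apply corollary~\ref{minors} with $H=2(w+1)h$ and $s=0,\ldots,w$. The
preimage of $Z_w$ in $X_{\kk}$ is open in a closed subset of
$\mathbb{A}_{\kk}$ defined by polynomials of degree at most
$8N^2h^2(w+1)^2\leq h^3(w+1)^2$. By B\'ezout's inequality, a closed
subset of $\C^d$ defined by any number of polynomials of degree at most
$\delta$ has at most $\delta^d$ irreducible components
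(\cite{HS}, prop.~2.3). Here $d\leq N^3$, and there are at most
$(2N+1)^n\leq h$ types $\kk$. So $Z_w$ is the union of at most $\nu(w)$
continuous images of irreducible sets.
\end{proof}

\subsection{The return time}

Define integers depending only on $N$ by
\begin{equation}\label{time}
w_0=0,\qquad w_{l+1}=w_l+\nu(w_l),\qquad L=2N^3+1,\qquad T=w_L+1.
\end{equation}

\begin{prop}\label{ret}
Let $x$ be a marked pair with $E$ trivial. Assume that, for
$0\leq s\leq T$, the vector $\beta+s\mu$ is $2(T+1)h$-separated and $x_s$
is semistable. Then $E_s$ is trivial for some $s$ with $1\leq s\leq T$.
\end{prop}

\begin{proof}
By lemma~\ref{ss}, the points $x_0,\ldots,x_T$ lie in $\BB$, and they
form an orbit segment of $\sigma$. Suppose that $x_1,\ldots,x_T$ all lie
in $\Theta$. Then $x_j\in Z_w$ whenever $j\geq1$ and $j+w\leq T$. Let
$d(j,w)$ be the largest dimension of a component of $Z_w$ containing
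$x_j$. We claim that if $j\geq1$, $w'=w+\nu(w)$ and $j+w'\leq T$, then
\begin{equation}\label{claim}
d(j+s,w)>d(j,w')\quad\textrm{for some }s\in\{0,\ldots,\nu(w)\}.
\end{equation}

Let $Y$ be a component of $Z_{w'}$ containing $x_j$, of dimension
$d(j,w')$. For $0\leq s\leq\nu(w)$, the set $\sigma^sY\cap U_w$ is
irreducible and locally closed, has the same dimension as $Y$, contains
$x_{j+s}$, and lies in $Z_w$. Hence $d(j+s,w)\geq d(j,w')$. Assume that
equality holds for every $s$. Then the closure $Y_s$ of $\sigma^sY$ in
$\BB$ is the closure of a component of $Z_w$. By lemma~\ref{count}, we
have $Y_s=Y_{s'}$ for some $s<s'$. Put
$$W=Y_s\cup\cdots\cup Y_{s'-1}=Y_{s+1}\cup\cdots\cup Y_{s'}.$$
Since $\Theta$ is closed, it contains $W$. For $s<l\leq s'$, the set
$\sigma^lY$ is dense in $Y_l\cap U'$, so that
$\sigma^{-1}(Y_l\cap U')\subset Y_{l-1}$ by continuity. Therefore
$\sigma^{-1}(W\cap U')\subset W$. Now $x_{j+s}\in W$, and
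$x_1,\ldots,x_T$ lie in $U'$. Going backwards along the orbit, we obtain
$x_0\in W\subset\Theta$, contrary to the triviality of $E$. This proves
(\ref{claim}).

Starting from $j_L=1$ and applying (\ref{claim}) repeatedly, we find
indices $j_l\geq1$ with $j_l+w_l\leq T$ and
$$d(j_L,w_L)<d(j_{L-1},w_{L-1})<\cdots<d(j_0,w_0).$$
These are $2N^3+2$ distinct integers in $[-N^3,N^3]$, which is
impossible.
\end{proof}

\begin{thm}\label{main}
Every realisable representation is the monodromy of a system
(\ref{fuchs}) whose exponents all satisfy $|\re\beta_{ij}|\leq C$, where
$C=2^{2^{6N^4}}$.
\end{thm}

\begin{proof}
Let $T$ be as in (\ref{time}). Take a marked pair with the given
monodromy and with $E$ trivial. It is semistable by lemma~\ref{ss}. If
$\|\re\beta\|_{\infty}>8h^2(T+1)$, proposition~\ref{dir} provides a
direction to which proposition~\ref{ret} applies. We get a new marked
pair with trivial bundle and the same monodromy, for which
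$\|\re\beta\|_1$ has decreased by at least $1$. This can happen only
finitely many times.

It remains to check that $8h^2(T+1)\leq C$. Put $y_l=h(w_l+1)$, so that
$y_0=h$. Since $w_{l+1}+1\leq2\nu(w_l)$, we have
$$y_{l+1}\leq2h^{3N^3+2}(w_l+1)^{2N^3}\leq y_l^{4N^3}.$$
Moreover $8h^2(T+1)\leq16hy_L\leq y_L^2$ and $\log_2h\leq2N^2$. Hence
$$\log_2\big(8h^2(T+1)\big)\leq4N^2(4N^3)^L\leq(4N^3)^{L+1}
\leq2^{6N^4},$$
because $4N^3\leq2^{2N}$ and $L+1\leq3N^3$ for $N\geq4$.
\end{proof}

\begin{ex}
Let $d\geq3$, $2\alpha\notin\Z$ and $B\in\mathrm{M}_2(\C)$, and consider
$$z\frac{dX}{dz}=\left(\begin{pmatrix}\alpha&0\\0&-\alpha\end{pmatrix}
+\frac{z^d}{z^d-1}\,B\right)X.$$
After a change of coordinate, this is a system (\ref{fuchs}) with
$m=d+2$. Take $\mu=(1,-1)$ at $z=0$ and $\mu=0$ elsewhere. The standard
basis is adapted to order $d-1$ at $0$, so
$E_s\simeq\OO_{\PP}(-s)\oplus\OO_{\PP}(s)$ for $0\leq2s<d$. If $B=0$,
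this holds for all $s\geq0$ and the bundle never becomes trivial again.
Semistability is thus needed in proposition~\ref{ret}. If the monodromy
is irreducible, all the $x_s$ are semistable and the bundle does become
trivial again, but not before $s\geq d/2$.
\end{ex}

\section{A criterion and an algorithm}

Every representation is the monodromy of a pair whose exponents have real
parts in $(-1,1)$, obtained by choosing logarithms of the local monodromy
matrices \cite{De}. A subset of a complex space is {\em analytically
constructible} if it is locally a finite union of differences of closed
analytic subsets.

\begin{cor}\label{crit}
Let $(E,\nabla)$ be such a pair for $\chi$, with lattices $\la_i$. Then
$\chi$ is realisable if and only if there are logarithmic lattices
\begin{equation}\label{box}
t^{C+1}\la_i\subset\la'_i\subset t^{-C-1}\la_i\qquad(1\leq i\leq m)
\end{equation}
which define a trivial bundle. The non-realisable representations form an
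analytically constructible subset of
$\operatorname{Hom}(\pi_1(\PP\setminus S),\GL_n(\C))$.
\end{cor}

\begin{proof}
The first statement follows from theorem~\ref{main} and
lemma~\ref{dist}. On a small neighbourhood $\Omega$ of a given
representation, the logarithms can be chosen holomorphically, so the
pairs $(E,\nabla)$ form a holomorphic family. The lattices (\ref{box})
correspond to the subspaces of $t^{-C-1}\la_i/t^{C+1}\la_i$ which are
stable under $t$ and $\theta$. They are parametrised by a closed analytic
subset $\mathcal{G}$ of the product of $\Omega$ with a finite union of
products of Grassmannians. By semicontinuity, the points of $\mathcal{G}$
where the bundle is not trivial form a closed analytic subset. The
realisable representations in $\Omega$ are the image of its complement
under the proper map $\mathcal{G}\to\Omega$. By the theorem of Chevalley
and Remmert \cite{Lo}, a proper holomorphic map sends analytically
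constructible sets to analytically constructible sets.
\end{proof}

Consider now a system $dX/dz=A(z)X$ with $A\in\mathrm{M}_n(\C(z))$.
Assume that the poles of $A\,dz$ lie in a finite set $S'$ with
$S\subset S'\subset\C$, and that their order is at most
$\mathfrak{p}+1$, with $\mathfrak{p}\geq0$. For $a\in S'$, let $\la_a$ be
the standard lattice at $a$. The system can be equivalent to a Fuchsian
one only if it is regular, that is, if all the lattices $F(\la_a)$ are
logarithmic. In that case, let $\rho$ be an integer bounding the absolute
values of the real parts of their exponents, and put
$$D=C+\rho+(n-1)\mathfrak{p}.$$

\begin{thm}\label{algo}
If some gauge transformation (\ref{gauge}) brings $A$ to the form
(\ref{fuchs}), then so does one which is holomorphic on
$\PP\setminus S'$ and has poles of order at most $D$. For $A$ and $S$
defined over $\Qb$, there is an algorithm which decides whether such a
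transformation exists, and computes one over $\Qb$ when it does.
\end{thm}

\begin{proof}
By theorem~\ref{main}, the meromorphic connection defined by $A$ contains
a trivial bundle $E'$ which is logarithmic on $S$, with
$|\re\beta_{ij}|\leq C$, and non-singular elsewhere. The columns of $P$
will be a basis of global sections of $E'$. Outside $S'$, the lattices of
$E'$ and the standard lattices all have zero exponents, so they coincide
by lemma~\ref{dist}. At $a\in S'$, the same lemma shows that the lattice
of $E'$ is contained in
$$t^{-C-\rho}F(\la_a)\subset t^{-C-\rho-(n-1)\mathfrak{p}}\la_a.$$
This proves the first statement.

The matrices $P$ with these pole bounds form a finite dimensional vector
space. On the coordinates of $P$ and the entries of the $B_i$, the
conditions
\begin{equation}\label{sys}
AP-\frac{dP}{dz}=P\sum_{i=1}^m\frac{B_i}{z-a_i},\qquad
\sum_{i=1}^m B_i=0,\qquad\det P\not\equiv0
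\end{equation}
amount to finitely many polynomial equations, together with the
non-vanishing of at least one of finitely many polynomials. If the data
are defined over $\Qb$, this system has a solution over $\C$ if and only
if it has one over $\Qb$. Elimination theory decides whether it does, and
produces a solution.
\end{proof}

The decision procedure is therefore as follows.
\begin{enumerate}
\item At each $a\in S'$, form the vectors $\theta^jf_l$ for
  $0\leq j\leq n-1$, where $(f_l)$ is the standard basis. Extract a basis
  of $F(\la_a)$ by the greedy algorithm, as in \cite{Co}. If one of these
  lattices is not logarithmic, there is no Fuchsian form.
\item Otherwise, compute their exponents, and deduce $\rho$ and $D$.
\item Solve (\ref{sys}) with poles of order at most $D$. A solution gives
  a Fuchsian form with poles in $S$. If there is no solution, then no
  such form exists.
\end{enumerate}

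\begin{thebibliography}{B-M-M}
\bibitem[A-B]{AB} D. V. Anosov, A. A. Bolibruch, {\it The Riemann-Hilbert
  problem}, Aspects of Mathematics E22, Vieweg, 1994.
\bibitem[Bo]{Bo} A. A. Bolibruch, Stable vector bundles with logarithmic
  connections and the Riemann-Hilbert problem, {\it Dokl. Math.} {\bf 64},
  2001.
\bibitem[B-M-M]{BMM} A. A. Bolibruch, S. Malek, C. Mitschi, On the
  generalized Riemann-Hilbert problem with irregular singularities,
  {\it Expo. Math.} {\bf 24}, 2006, arXiv:math/0410483.
\bibitem[C-C]{CC} E. Compoint, E. Corel, Stable flags, trivializations and
  regular connections, {\it Pacific J. Math.} {\bf 263}, 2013.
\bibitem[Co]{Co} E. Corel, G\'erard-Levelt membranes, arXiv preprint,
  January 2012.
\bibitem[De]{De} P. Deligne, {\it \'Equations diff\'erentielles \`a points
  singuliers r\'eguliers}, Lect. Notes in Math. 163, Springer, 1970.
\bibitem[D-W]{DW} A. W. M. Dress, W. Wenzel, Valuated matroids: a new look
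  at the greedy algorithm, {\it Appl. Math. Letters} {\bf 3}, 1990,
  pp. 33--35.
\bibitem[F-T]{FT} A. Frank, \'E. Tardos, An application of simultaneous
  Diophantine approximation in combinatorial optimization,
  {\it Combinatorica} {\bf 7}, 1987, pp. 49--65.
\bibitem[G-L]{GL} R. G\'erard, A. H. M. Levelt, Invariants mesurant
  l'irr\'egularit\'e en un point singulier des syst\`emes d'\'equations
  diff\'erentielles lin\'eaires, {\it Ann. Inst. Fourier} {\bf 23}, 1973,
  pp. 157--195.
\bibitem[Gl]{Gl} A. I. Gladyshev, On the Riemann-Hilbert problem in
  dimension 4, {\it J. Dynam. Control Systems} {\bf 6}, 2000.
\bibitem[H-S]{HS} J. Heintz, C.-P. Schnorr, Testing polynomials which are
  easy to compute, {\it Proc. 12th ACM Symposium on Theory of Computing},
  1980, pp. 262--272.
\bibitem[J-M]{JM} M. Jimbo, T. Miwa, Monodromy preserving deformation of
  linear ordinary differential equations with rational coefficients II,
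  {\it Physica D} {\bf 2}, 1981, pp. 407--448.
\bibitem[J-S-Y]{JSY} M. Joswig, B. Sturmfels, J. Yu, Affine buildings and
  tropical convexity, {\it Albanian J. Math.} {\bf 1}, 2007, pp. 187--211.
\bibitem[K-T]{KT} S. Keel, J. Tevelev, Geometry of Chow quotients of
  Grassmannians, {\it Duke Math. J.} {\bf 134}, 2006, pp. 259--311.
\bibitem[Ko]{Ko} V. P. Kostov, Fuchsian linear systems on
  $\mathbb{CP}^1$ and the Riemann-Hilbert problem, {\it C. R. Acad. Sci.
  Paris} {\bf 315}, 1992, pp. 143--148.
\bibitem[L-MB]{LM} G. Laumon, L. Moret-Bailly, {\it Champs alg\'ebriques},
  Springer, 2000.
\bibitem[Le]{Le} R. N. Lee, Reducing differential equations for multiloop
  master integrals, {\it J. High Energy Phys.}, 2015, no. 4, 108.
\bibitem[L-P]{LP} R. N. Lee, A. A. Pomeransky, Normalized Fuchsian form on
  Riemann sphere and differential equations for multiloop integrals,
  arXiv:1707.07856.
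\bibitem[\L o]{Lo} S. \L ojasiewicz, {\it Introduction to complex analytic
  geometry}, Birkh\"auser, 1991.
\bibitem[M-W]{MW} D. W. Masser, G. W\"ustholz, Zero estimates on group
  varieties I, {\it Invent. Math.} {\bf 64}, 1981, pp. 489--516.
\bibitem[N-Y]{NY} D. Novikov, S. Yakovenko, Trajectories of polynomial
  vector fields and ascending chains of polynomial ideals, {\it Ann. Inst.
  Fourier} {\bf 49}, 1999, pp. 563--609.
\bibitem[Vy]{Vy} I. V. Vyugin, Constructive solvability conditions for the
  Riemann-Hilbert problem, {\it Math. Notes} {\bf 77}, 2005.
\end{thebibliography}

\end{document}
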